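\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bg}{\mathbf{g}}
\renewcommand{\rho}{\varrho}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\FillRad}{FillRad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Filling metric spaces by probability measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
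We prove that a compact subset $Y$ of a Banach space with $m$-dimensional Hausdorff content $\HC_m(Y)<1$ can be homotoped into a polyhedron of dimension less than $m$ inside an open set that lies within distance $L=5\sqrt m+27$ of $Y$ and has content at most $(2L)^m$. In the isoperimetric inequality of Liokumovich, Lishak, Nabutovsky and Rotman this replaces the radius constant $(1500m)^m$ by $L$, and the isoperimetric constant $(100m)^m$ by $(2L)^{m+1}$. In Hilbert spaces one can take $L=14$. In $l^\infty$ the radius constant must grow at least like $\log m/\log\log m$, which disproves two conjectures that predicted a bounded constant.

The systolic inequality that motivated those conjectures is nevertheless true. We show that every closed essential Riemannian manifold satisfies $\sys_1(M^n)\le 3\sqrt n\,\vol(M^n)^{1/n}$. The order $\sqrt n$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

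\subsection{Isoperimetric inequalities.}

For a real $m>0$, the \emph{$m$-dimensional Hausdorff content} $\HC_m(A)$ of a subset $A$ of a metric space is the infimum of the sums $\sum_i r_i^m$, where $r_i$ are the radii of countably many balls covering $A$. The quantity $\HC_m(A)^{1/m}$ does not increase with $m$. We write $N_R(A)$ for the open $R$-neighbourhood of $A$. All Banach spaces are real, and a \emph{polyhedron} in a Banach space is a finite union of affine simplices.

Liokumovich, Lishak, Nabutovsky and Rotman \cite[Theorems 1.1 and 3.1]{LLNR} considered a continuous map $f$ with compact image from a closed subset $Y$ of a metric space $X$ to a Banach space. Assuming $\HC_m(f(Y))>0$, they constructed an extension $F$ to $X$ with
$$\HC_{m+1}(F(X))\le (100m)^m\,\HC_m(f(Y))^{\frac{m+1}{m}}.$$
Apart from an $\lceil m\rceil$-dimensional complex, its image stays within distance $(1500m)^m\HC_m(f(Y))^{1/m}$ of $f(Y)$. We call the two coefficients the \emph{isoperimetric constant} and the \emph{radius constant}. Our main theorem improves both. Throughout the paper, given $m>0$ and a Banach space $B$, we put
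\begin{equation}\label{eq:L}
L=\begin{cases} 14&\text{if $B$ is a Hilbert space,}\\ 5\sqrt m+27&\text{otherwise.}\end{cases}
\end{equation}

\begin{theorem}\label{extension}
Let $Y$ be a closed subset of a metric space $X$, let $f:Y\to B$ be a continuous map with compact image, and let $h>\HC_m(f(Y))$. Put $R=Lh^{1/m}$. There are a continuous extension $F:X\to B$ of $f$ and a polyhedron $P$ of dimension at most $\lceil m\rceil$ such that
$$\HC_{m+1}(F(X))\le (2L)^{m+1}h^{\frac{m+1}{m}}\qquad\text{and}\qquad F(X)\subset N_R(f(Y))\cup P.$$
The polyhedron can be chosen inside any given $(\lceil m\rceil-1)$-connected open set containing $N_R(f(Y))$.
\end{theorem}

Avvakumov and Nabutovsky \cite[Theorem 1.5]{AN} strengthened the result of \cite{LLNR} to a \emph{boxing inequality}, which bounds $\HC_m$ rather than $\HC_{m+1}$ of a homotopy into a complex of dimension $\lceil m\rceil-1$. Their statement does not specify the constants. We deduce Theorem \ref{extension} from an inequality of this stronger kind.

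\begin{theorem}\label{boxing}
Let $Y\subset B$ be compact, and let $h>\HC_m(Y)$. There are open sets $U$ and $O$ with
$$Y\subset U\subset O\subset N_{Lh^{1/m}}(Y),\qquad \HC_m(O)\le (2L)^mh,$$
such that the inclusion $U\to O$ is homotopic in $O$ to a map into a polyhedron $K\subset O$ of dimension at most $\lceil m\rceil-1$.
\end{theorem}

Even without any control of the content, the best earlier bound for the radius that we know of is linear in $m$. It follows from Nabutovsky's estimate $UW_{m-1}\le 8m\HC_m^{1/m}$ for the Urysohn width \cite{N}, obtained for integer $m$ by refining a method of Papasoglu \cite{P}.

\begin{corollary}\label{codimone}
Let $D$ be a bounded open set in a $d$-dimensional Banach space, and let $0<m\le d-1$. Then $\HC_m(D)\le(2L)^m\HC_m(\partial D)$. In a Euclidean space, $\HC_m(D)\le 28^m\HC_m(\partial D)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{boxing} to $Y=\partial D$. Suppose that $z\in D\setminus O$. As $\dim K\le d-2$, the inclusion $\partial D\to B\setminus\{z\}\simeq S^{d-1}$ is null-homotopic. This contradicts Borsuk's separation theorem, because $z$ lies in a bounded component of $B\setminus\partial D$. Hence $D\subset O$.
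\end{proof}

\subsection{The radius constant is unbounded.}

Conjecture 1.4(b) of \cite{LLNR} predicts that a compact set $Y\subset l^\infty$ can be mapped to an $(\lceil m\rceil-1)$-dimensional complex with no point moving by more than $\HC_m(Y)^{1/m}$. Conjecture 1.6(1) of \cite{AN} predicts this in every Banach space, up to an absolute factor. Both are false.

\begin{theorem}\label{lower}
Let $m$ be sufficiently large, $n=\lceil m\rceil$, and $R=\frac{\log m}{15\log\log m}$. There is a continuous map $f$ from $\RP^n$ to a finite-dimensional space $l_\infty^N$ whose image $Y$ has the following properties:
\begin{enumerate}
\item $\HC_m(Y)^{1/m}\le 2$;
\item $f_*[\RP^n]\ne0$ in $H_n(N_R(Y)\cup P;\Z_2)$ for every polyhedron $P$ of dimension at most $n$.
\end{enumerate}
\end{theorem}

Thus $f$ has no extension to the cone over $\RP^n$ with image in $N_R(Y)\cup P$. Also, every map from $Y$ to an $(n-1)$-dimensional complex in $l^N_\infty$ moves some point by at least $R$, since otherwise the straight-line homotopy would contradict (2). The same holds in $l^\infty$, which projects onto $l_\infty^N$ with norm one.

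\medskip\noindent
{\bf Remarks and questions.}
1. The optimal radius constant for arbitrary Banach spaces is therefore between a multiple of $\log m/\log\log m$ and $5\sqrt m+27$. We have not determined its order of growth.

\noindent
2. Conjecture 1.6(2) of \cite{AN} asks for a bound $C^m\HC_m(Y)$ on the content of the homotopy. Theorem \ref{boxing} gives this bound in Hilbert spaces. We do not know whether it holds in general, or whether the isoperimetric constant must grow at all.

\noindent
3. We control the set in which the homotopy takes place. Unlike \cite{LLNR} and \cite{AN}, we do not bound how far an individual point travels inside this set. In particular, we obtain no new upper bound for the Urysohn width.

\subsection{Systolic inequalities.}

Let $\sys_1(X)$ be the infimal length of a non-contractible loop in $X$. A connected complex $X$ is \emph{$m$-essential} if its classifying map $X\to K(\pi_1(X),1)$ does not factor, up to homotopy, through a complex of dimension $m-1$. A closed $n$-manifold that is essential in the sense of Gromov \cite{G} is $n$-essential. The \emph{filling radius} $\FillRad(M)$ of a closed connected Riemannian manifold is the infimum of those $R$ for which its fundamental class vanishes in $N_R(M)\subset L^\infty(M)$. Here $M$ is embedded by the Kuratowski map $x\mapsto\dist(x,\cdot)$.

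Gromov \cite{G} bounded $\FillRad(M^n)$, and for essential manifolds $\sys_1(M^n)$, by a dimensional constant times $\vol(M^n)^{1/n}$. Nabutovsky \cite{N} obtained the constants $n/2$ and $n$, respectively. The conjecture that the correct order is $\sqrt n$ is discussed in \cite{LLNR}, \cite{N} and \cite{AN}. It would have followed from either of the conjectures refuted above. Our method proves it directly.

\begin{theorem}\label{systolic}
Every closed connected Riemannian manifold $M^n$ satisfies
$$\FillRad(M^n)\le\sqrt{\frac{2n}{\pi e}}\,\vol(M^n)^{1/n}.$$
If $M^n$ is $n$-essential, then
$$\sys_1(M^n)\le 6\sqrt{\frac{2n}{\pi e}}\,\vol(M^n)^{1/n}<3\sqrt n\,\vol(M^n)^{1/n}.$$
\end{theorem}

\noindent
{\bf Example.} For the round $\RP^n$ the ratio $\sys_1/\vol^{1/n}$ equals $(\pi+o(1))\sqrt{n/(2\pi e)}$, and $\FillRad\ge\sys_1/6$. So both constants in Theorem \ref{systolic} are asymptotically within a factor $12/\pi<4$ of the optimal ones.

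\medskip
The constant in the systolic inequality for Hausdorff content \cite[Theorem 1.8]{LLNR} also becomes $O(\sqrt m)$.

\begin{theorem}\label{systolicHC}
Let $m$ be a positive integer, and let $X$ be an $m$-essential finite complex with a length metric inducing its topology. Then $\sys_1(X)\le 6(5\sqrt m+27)\HC_m(X)^{1/m}$.
\end{theorem}

\subsection{Plan of the paper.}

The arguments of \cite{G}, \cite{W}, \cite{LLNR}, \cite{P} and \cite{N} lower the dimension one unit at a time, and the constants deteriorate at every step. We use no induction on the dimension. Instead, we fill a space by the barycentres of a suitable set of probability measures on it.

The idea is easiest to describe for a Riemannian manifold $M^n$. Consider the set $\Omega$ of pairs $(p,\tau)$, where $p$ is a probability measure on $M$ and $\tau>0$, subject roughly to three conditions:
\begin{itemize}
\item the entropy of $p$ is at least that of a Gaussian in $\R^n$ with variance $\tau$ in each direction;
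\item every $1$-Lipschitz function has variance at most $\tau$;
\item the average distance to the barycentre of $p$ is at most $2\sqrt{n\tau}$.
\end{itemize}
Very narrow Gaussians give a map $M\to\Omega$. The first condition bounds $\tau$ in terms of the volume, and the third then keeps the barycentre close to $M$. The main point is that $\Omega$ has homotopy dimension less than $n$. Each of the three conditions is given by a function satisfying the same parabolic differential inequality. That inequality bounds the indices of the relevant critical points of the height function $\tau$.

The idea of bounding the dimensions of Morse cells through a trace estimate, with bounds logarithmic in the number of vertices, comes from the work of Frick, Hosseini, Myzelev, Narnapatti and Vasileuski \cite{FHMNV} on triangulations of $\RP^n$. The principle that partial convexity bounds the homotopy dimension goes back to Andreotti and Frankel \cite{AF}, Sha \cite{S} and Wu \cite{Wu}. The way we balance entropy against variance is modelled on Eldan's stochastic localization \cite{E}. To treat coverings by balls of unequal radii $r_i$ we give the $i$th ball its own time $\tau+r_i^2$, as one would shift the backward heat kernel in Huisken's monotonicity formula \cite{H}.

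Section 2 contains the differential inequalities and the Morse-theoretic lemma. All measures there live on a finite set. Theorems \ref{extension} and \ref{boxing} are proved in Section 3. In Section 4 we prove Theorem \ref{lower} by iterating along a tree a pattern used by Adiprasito, Avvakumov and Karasev \cite{AAK} to triangulate $\RP^n$ with few vertices. Section 5 treats the systolic inequalities.

\section{Entropy, variance and distance inequalities}

Fix an integer $n\ge1$, points $x_1,\dots,x_N$ of a Banach space $B$, and numbers $r_i\ge0$, $\mu_i>0$. Let $\Delta$ be the open simplex of probability vectors $p=(p_1,\dots,p_N)$ with all $p_i>0$. On $\Delta\times(0,\infty)$, with coordinates $(p,\tau)$, define
$$\omega_i=\frac1{\tau+r_i^2},\qquad W=\sum_ip_i\omega_i,\qquad \rho=W^{-1/2},\qquad c=\frac1W\sum_ip_i\omega_ix_i .$$
Thus $c$ is a weighted barycentre, and $\rho\ge\sqrt\tau$. If all $r_i$ vanish, then $\rho=\sqrt\tau$ and $c=\sum_ip_ix_i$.

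For functions on $\{1,\dots,N\}$ we write $\langle u,v\rangle=\sum_ip_iu(i)v(i)$ and $|u|_p^2=\langle u,u\rangle$. A \emph{frame} at $p$ is an orthonormal $n$-tuple $u_1,\dots,u_n$ of functions orthogonal to the constants. Every $n$-dimensional subspace of the tangent space to $\Delta$ at $p$ is spanned by the vectors $u_kp=(u_k(i)p_i)_i$ for some frame.

Given a frame and a smooth function $\Phi$, let $D_k\Phi$ and $D_k^2\Phi$ be the first and second derivatives of $s\mapsto\Phi(p+su_kp,\tau)$ at $s=0$. Put
$$\nabla\Phi=\sum_{k=1}^n(D_k\Phi)u_k,\qquad \cL\Phi=\frac12\sum_{k=1}^nD_k^2\Phi-\rho^2\,\partial_\tau\Phi .$$
The product and chain rules take the form
$$\cL(\Phi\Psi)=\Phi\cL\Psi+\Psi\cL\Phi+\langle\nabla\Phi,\nabla\Psi\rangle,\qquad \cL(\phi\circ\Phi)=\phi'\,\cL\Phi+\tfrac12\phi''\,|\nabla\Phi|_p^2 .$$

\begin{definition}
A function $\Phi$ is a \emph{subsolution} on an open subset of $\Delta\times(0,\infty)$ if it is smooth there and $\cL\Phi\ge0$ at every point of the subset, for every frame.
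\end{definition}

\begin{lemma}[Homotopy dimension]\label{morse}
Let $\Phi_1,\dots,\Phi_J$ be continuous functions on $\Delta\times(0,\infty)$, and let $\Omega$ be the set where all of them are negative. Suppose that they are subsolutions on $\Omega$ and that $\tau$ is bounded on $\Omega$. Then every compact subset of $\Omega$ lies in a compact set $T\subset\Omega$ that is homotopy equivalent to a finite simplicial complex of dimension at most $n-1$.
\end{lemma}

\begin{proof}
The function
$$\Psi=\sum_j\frac1{-\Phi_j}+\sum_i\frac1{p_i}+\frac1\tau$$
is a subsolution on $\Omega$. For the first sum this follows from the chain rule, and for the other terms it is immediate. The sublevel sets of $\Psi$ in $\Omega$ are compact. Let $T$ be the sublevel set of a regular value so large that $T$ contains the given compact set. It is a compact manifold with boundary.

Let $\lambda$ be a non-constant affine function of $(p,\tau)$. Call a point of $\partial T$ an \emph{upper point} of $\lambda$ if $d\Psi=a\,d\lambda$ there with $a>0$. At such a point $-\lambda|_{\partial T}$ is critical, and its Hessian is the restriction of $a^{-1}d^2\Psi$ to the tangent space of $\partial T$. We use the following standard fact of Morse theory on manifolds with boundary \cite{B}, \cite{La}. Since $\lambda$ has no critical points in $T$, if $\lambda|_{\partial T}$ is a Morse function, then $T$ is homotopy equivalent to a CW complex with one cell for each upper point. The dimension of the cell is the index of $-\lambda|_{\partial T}$ at that point.

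First take $\lambda=\tau$. At an upper point $\partial_\tau\Psi>0$, and the tangent space of $\partial T$ is the tangent space of $\Delta$. For every frame,
$$\sum_kD_k^2\Psi\ge2\rho^2\,\partial_\tau\Psi>0 .$$
Hence $d^2\Psi$ is not negative semidefinite on any $n$-dimensional subspace tangent to $\partial T$ at an upper point. By compactness of $\partial T$ and of the Grassmannian, the same holds at the upper points of every $\lambda$ sufficiently close to $\tau$. By Sard's theorem we can choose such a $\lambda$ with $\lambda|_{\partial T}$ Morse. All cells then have dimension at most $n-1$. Finally, a finite CW complex is homotopy equivalent to a finite simplicial complex of the same dimension.
\end{proof}

We now construct subsolutions. For a functional $g\in B^*$ put
$$E=\sum_ip_i\log\frac{p_i(\tau+r_i^2)^{n/2}}{\mu_i},\qquad V_g=\sum_ip_i\omega_i\,g(x_i-c)^2 .$$
Jensen's inequality gives
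\begin{equation}\label{eq:taubound}
E\ge\frac n2\log\tau-\log\sum_i\mu_i ,
\end{equation}
so an upper bound for $E$ bounds $\tau$.

In the computations below a point and a frame are fixed. Let $\Pi$ be the orthogonal projection onto the span of the frame, and let $\Pi^\perp=1-\Pi$. Put
$$\theta(i)=\frac{\omega_i}W,\qquad v_g(i)=\theta(i)\,g(x_i-c),\qquad \alpha_g=|\Pi^\perp v_g|_p,\qquad \beta=|\Pi^\perp\theta|_p .$$

\begin{lemma}[Entropy and variance inequalities]\label{variance}
We have
$$\cL E=0,\qquad \cL V_g=W\alpha_g^2,\qquad \nabla g(c)=\Pi v_g,\qquad \cL g(c)=\langle\Pi^\perp\theta,\Pi^\perp v_g\rangle .$$
In particular, $E$ and $V_g$ are subsolutions.
\end{lemma}

\begin{proof}
Since $D_k^2E=|u_k|_p^2=1$ and $\partial_\tau E=nW/2$, we get $\cL E=0$.

For a fixed function $\xi$ on $\{1,\dots,N\}$, the sum $S_\xi=\sum_ip_i\omega_i\xi(i)$ is linear in $p$. As $\partial_\tau\omega_i=-\omega_i^2$, we have $\nabla S_\xi=W\,\Pi(\theta\xi)$ and $\cL S_\xi=W\langle\theta,\theta\xi\rangle$. In particular,
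\begin{equation}\label{eq:W}
\nabla W=W\,\Pi\theta,\qquad \cL W=W|\theta|_p^2 .
\end{equation}
Translate all $x_i$ so that $c=0$ at the point under consideration, and take $\xi(i)=g(x_i)$. Then $\theta\xi=v_g$ at this point. Applying $\nabla$ and $\cL$ to the identity $Wg(c)=S_\xi$ gives
$$\nabla g(c)=\Pi v_g,\qquad \cL g(c)+\langle\Pi\theta,\Pi v_g\rangle=\langle\theta,v_g\rangle .$$
Finally, $V_g=S_{\xi^2}-Wg(c)^2$, so $\cL V_g=W|v_g|_p^2-W|\Pi v_g|_p^2$.
\end{proof}

To control the distances $\|x_i-c\|$ we need a separate functional for each $i$. For an $N$-tuple $\bg=(g_1,\dots,g_N)$ of functionals of norm at most $1$, and for $g\in B^*$, put
$$A_\bg=\sum_ip_i\bigl(g_i(x_i-c)-r_i\bigr),\qquad \ell_g=\rho\sqrt{\max(2-V_g,0)} .$$
If $B$ is a Hilbert space, we also put
$$V=\sum_ip_i\omega_i\|x_i-c\|^2,\qquad \ell=\rho\sqrt{\max(2-V,0)} .$$
The function $V$ is a finite sum of functions $V_g$, so it is a subsolution.

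\begin{lemma}[Distance inequality]\label{distance}
\leavevmode
\begin{itemize}
\item[(a)] On the set where $V_{g_i}<1$ for all $i$, the function
$$G_\bg=A_\bg-\frac1{\sqrt{2n}}\sum_ip_i\ell_{g_i}-2\sqrt n\,\rho-(3\sqrt n+2)\sqrt\tau$$
is a subsolution.
\item[(b)] If all $r_i$ vanish, then $A_\bg-2\sqrt{n\tau}$ is a subsolution on the same set.
\item[(c)] If $B$ is a Hilbert space, then $A_\bg-\ell-2\sqrt\tau$ is a subsolution on $\{V<1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\Lambda=\rho^2/\sqrt\tau$. Since $\theta(i)\le\rho^2/\tau$ and $\sum_ip_i\theta(i)=1$, we have
\begin{equation}\label{eq:Lambda}
\cL(-\sqrt\tau)=\frac\Lambda2,\qquad \rho\le\Lambda,\qquad \rho|\theta|_p\le\Lambda,\qquad |v_g|_p^2\le\Lambda^2V_g .
\end{equation}
Let $\kappa_i=(\sum_ku_k(i)^2)^{1/2}$. Then $\sum_ip_i\kappa_i^2=n$ and $\sum_ip_i\kappa_i\le\sqrt n$. Every function $u$ in the span of the frame satisfies $|u(i)|\le\kappa_i|u|_p$.

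Since $D_kp_i=p_iu_k(i)$, the product rule gives
\begin{equation}\label{eq:product}
\cL(p_i\Phi)=p_i\bigl(\cL\Phi+(\nabla\Phi)(i)\bigr).
\end{equation}
Together with Lemma \ref{variance} this yields
\begin{equation}\label{eq:LA}
\cL A_\bg=-\sum_ip_i\langle\Pi^\perp\theta,\Pi^\perp v_{g_i}\rangle-\sum_ip_i(\Pi v_{g_i})(i).
\end{equation}
If all $V_{g_i}<1$, the second sum is at most $\sum_ip_i\kappa_i\Lambda\le\sqrt n\,\Lambda$.

\smallskip
\emph{Proof of (b).} Here $\theta=1$, so $\Pi\theta=0$ and $\langle\theta,v_g\rangle=0$. The first sum in \eqref{eq:LA} vanishes. The second is compensated by $\cL(-2\sqrt{n\tau})=\sqrt n\,\Lambda$.

\smallskip
\emph{Proof of (a).} By \eqref{eq:LA},
\begin{equation}\label{eq:a1}
\cL A_\bg\ge-\sum_ip_i\alpha_{g_i}\beta-\sqrt n\,\Lambda .
\end{equation}
Suppose that $V_g<1$, and apply $\cL$ to the identity $W\ell_g^2=2-V_g$. Using \eqref{eq:W} and dividing by $W$, we get
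$$\ell_g^2|\theta|_p^2+2\ell_g\langle\theta,\nabla\ell_g\rangle+|\nabla\ell_g|_p^2+2\ell_g\cL\ell_g=-\alpha_g^2 .$$
With $z_g=\nabla\ell_g+\ell_g\Pi\theta$ this reads
\begin{equation}\label{eq:ell}
-2\ell_g\,\cL\ell_g=\alpha_g^2+\ell_g^2\beta^2+|z_g|_p^2 .
\end{equation}
For $g=0$ we have $\ell_0=\sqrt2\,\rho$, and therefore
\begin{equation}\label{eq:a2}
\cL(-2\sqrt n\,\rho)\ge\sqrt n\,\rho\,\beta^2 .
\end{equation}
For general $g$, identity \eqref{eq:ell} gives
\begin{align*}
-\cL\ell_g-(\nabla\ell_g)(i)&\ge\frac{\alpha_g^2+|z_g|_p^2}{2\ell_g}-\kappa_i|z_g|_p-\kappa_i\ell_g|\theta|_p\\
&\ge\frac{\alpha_g^2}{2\ell_g}-\frac{\kappa_i^2\ell_g}2-\kappa_i\ell_g|\theta|_p .
\end{align*}
Take $g=g_i$, multiply by $p_i/\sqrt{2n}$ and sum over $i$. By \eqref{eq:product}, \eqref{eq:Lambda} and the bound $\ell_g\le\sqrt2\,\rho$,
\begin{equation}\label{eq:a3}
\cL\Bigl(-\frac1{\sqrt{2n}}\sum_ip_i\ell_{g_i}\Bigr)\ge\sum_i\frac{p_i\alpha_{g_i}^2}{4\sqrt n\,\rho}-\Bigl(\frac{\sqrt n}2+1\Bigr)\Lambda .
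\end{equation}
Add \eqref{eq:a1}, \eqref{eq:a2} and \eqref{eq:a3}. The multiples of $\Lambda$ cancel against the contribution $(\frac32\sqrt n+1)\Lambda$ of the last term of $G_\bg$. What remains is
$$\cL G_\bg\ge\sum_ip_i\Bigl(\frac{\alpha_{g_i}^2}{4\sqrt n\,\rho}-\alpha_{g_i}\beta+\sqrt n\,\rho\,\beta^2\Bigr)\ge0 .$$

\smallskip
\emph{Proof of (c).} Let $g^1,\dots,g^q$ be orthonormal coordinates on the span of the $x_i$, so that $V=\sum_jV_{g^j}$. On this span $g_i=\sum_ja_j(i)g^j$ with $\sum_ja_j(i)^2\le1$. Put $\alpha=(\sum_j\alpha_{g^j}^2)^{1/2}$. Then $\alpha_{g_i}\le\alpha$, so the first sum in \eqref{eq:LA} is at most $\alpha\beta$. By \eqref{eq:Lambda}, the second sum is
$$\sum_j\langle a_j,\Pi v_{g^j}\rangle\le\Bigl(\sum_j|a_j|_p^2\Bigr)^{1/2}\Bigl(\sum_j|v_{g^j}|_p^2\Bigr)^{1/2}\le\Lambda .$$
Since $\cL V=W\alpha^2$, the derivation of \eqref{eq:ell} gives $-2\ell\,\cL\ell\ge\alpha^2+\ell^2\beta^2$. Thus $\cL(-\ell)\ge\alpha\beta$. As $\cL(-2\sqrt\tau)=\Lambda$, the assertion follows.
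\end{proof}

\section{Boxing and isoperimetric extension inequalities}

Let $Y$ and $h$ be as in Theorem \ref{boxing}, and let $n=\lceil m\rceil$. Cover $Y$ by finitely many open balls $B_i=B(x_i,r_i)$, $i=1,\dots,N$, each meeting $Y$, with $\sum_ir_i^m<h$. Put $U=\bigcup_iB_i$. We use the notation of Section 2 for these $x_i$ and $r_i$, with $\mu_i=r_i^n$.

\subsection{The set $O$.}
For $z\in B$ let $d_i(z)=\|z-x_i\|+r_i$. Define $O$ as the set of all $z$ for which there is $t>0$ with
\begin{equation}\label{eq:O}
\sum_{i:\ d_i(z)<t}r_i^m>\Bigl(\frac tL\Bigr)^m .
\end{equation}
This set is open. Taking $t=3r_i$ shows that it contains each ball $B(x_i,2r_i)$.

\begin{lemma}\label{sizeO}
$O\subset N_{Lh^{1/m}}(Y)$ and $\HC_m(O)\le(2L)^mh$.
\end{lemma}

\begin{proof}
For each $z\in O$ choose $t(z)$ satisfying \eqref{eq:O}. Then $t(z)<Lh^{1/m}$. The ball $B(z,t(z))$ contains all the balls $B_i$ counted in \eqref{eq:O}, and there is at least one of them. This proves the inclusion.

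Fix $\lambda>1$, and select disjoint balls $B(z_j,t(z_j))$ one after another. At each step, among the balls disjoint from those already selected, take one whose radius is at least $1/\lambda$ times the supremum of their radii. The process stops after at most $N$ steps, and $\sum_jt(z_j)^m\le L^mh$ by \eqref{eq:O}. For $z\in O$, the first selected ball that meets $B(z,t(z))$ has $t(z_j)\ge t(z)/\lambda$. Hence the balls $B(z_j,(1+\lambda)t(z_j))$ cover $O$. Now let $\lambda\to1$.
\end{proof}

\subsection{The set of measures.}
Choose a finite set $\cG$ of functionals of norm at most $1$ such that
$$\max_{g\in\cG}g(x)\ge\Bigl(1-\frac1L\Bigr)\|x\|$$
for all $x$ in the span of the $x_i$. Define $\Omega\subset\Delta\times(0,\infty)$ by the inequalities
\begin{equation}\label{eq:Omega}
E<\log\frac3e,\qquad V_g<1\quad(g\in\cG),\qquad G_\bg<0\quad(\bg\in\cG^N).
\end{equation}
If $B$ is a Hilbert space, use instead
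\begin{equation}\label{eq:OmegaH}
E<\log\frac3e,\qquad V<1,\qquad A_\bg-\ell-2\sqrt\tau<0\quad(\bg\in\cG^N).
\end{equation}
By \eqref{eq:taubound} and Lemmas \ref{variance} and \ref{distance}, Lemma \ref{morse} applies to $\Omega$. Recall that $\sqrt\tau\le\rho$ and that $\ell_g$ and $\ell$ are at most $\sqrt2\,\rho$. So on $\Omega$ we have
\begin{equation}\label{eq:C}
A_\bg<C\rho\qquad\text{for all }\bg\in\cG^N,
\end{equation}
where $C=5\sqrt n+3$ in the case \eqref{eq:Omega} and $C=2+\sqrt2$ in the case \eqref{eq:OmegaH}.

\begin{lemma}\label{barycentre}
$c(\Omega)\subset O$.
\end{lemma}

\begin{proof}
Suppose that $c\notin O$ at some point of $\Omega$, and write $d_i=d_i(c)$. Since $n\ge m$, for all $t>0$ we have
\begin{equation}\label{eq:sparse}
\sum_{d_i<t}r_i^n\le\Bigl(\sum_{d_i<t}r_i^m\Bigr)^{n/m}\le\Bigl(\frac tL\Bigr)^n .
\end{equation}
In particular, $r_i\le d_i/L$. For a suitable $g_i\in\cG$ it follows that
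$$g_i(x_i-c)-r_i\ge\Bigl(1-\frac1L\Bigr)(d_i-r_i)-r_i\ge\Bigl(1-\frac3L\Bigr)d_i .$$
Put $s=\frac{n(L-3)}{LC\rho}$. Then \eqref{eq:C} gives $s\sum_ip_id_i\le n$.

We estimate $\Sigma=\sum_ir_i^ne^{-sd_i}$ in two ways. By \eqref{eq:sparse},
$$\Sigma=\int_0^\infty se^{-st}\sum_{d_i<t}r_i^n\,dt\le\frac{n!}{(sL)^n}=\frac{n!}{n^n}\Bigl(\frac{C\rho}{L-3}\Bigr)^n .$$
On the other hand, two applications of Jensen's inequality give
\begin{align*}
\log\Sigma&\ge\sum_ip_i\log\frac{r_i^ne^{-sd_i}}{p_i}=-E-\frac n2\sum_ip_i\log\omega_i-s\sum_ip_id_i\\
&>\log\frac e3+n\log\rho-n .
\end{align*}
Compare the two bounds and use $n!\le e\sqrt n\,(n/e)^n$:
$$\Bigl(\frac{L-3}C\Bigr)^n<3\sqrt n\le1+2\sqrt n+2(n-1)\le\Bigl(1+\frac2{\sqrt n}\Bigr)^n .$$
So $L<3+C(1+2/\sqrt n)$. For $C=2+\sqrt2$ the right side is less than $14$. For $C=5\sqrt n+3$ it is at most $5\sqrt n+22\le5\sqrt m+27$. In both cases this contradicts \eqref{eq:L}.
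\end{proof}

\subsection{Proof of Theorem \ref{boxing}.}
In view of Lemma \ref{sizeO}, it remains to construct the homotopy. Let $\cN\subset\overline\Delta$ be the nerve of the covering, that is, the compact set of those $p$ for which the balls $B_i$ with $p_i>0$ have a common point. A partition of unity gives a continuous map $y\mapsto p(y)$ from $U$ to $\cN$ such that $p_i(y)>0$ only if $y\in B_i$.

All $r_i$ are positive, so $c$, $\rho$ and the functions in \eqref{eq:Omega} and \eqref{eq:OmegaH} extend continuously to $\overline\Delta\times[0,\infty)$. We claim that the strict inequalities defining $\Omega$ hold on $\cN\times\{0\}$. Let $p\in\cN$, and let $y$ belong to every $B_i$ with $p_i>0$. At $(p,0)$ we have $E=\sum_ip_i\log p_i\le0$. A weighted mean minimizes the weighted sum of squared deviations, so $V_g$ and $V$ are at most
$$\sum_ip_i\frac{\|x_i-y\|^2}{r_i^2}<1 .$$
By the Cauchy--Schwarz inequality,
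\begin{equation}\label{eq:cy}
\|c-y\|\le\rho^2\sum_i\frac{p_i}{r_i}\le\rho\le\max_{p_i>0}r_i .
\end{equation}
Therefore $A_\bg<\|c-y\|\le\rho$. This implies the last group of inequalities, because $\rho\le2\sqrt n\,\rho$ and, in the Hilbert case, $\rho\le\ell$. The claim is proved.

Fix $p^*\in\Delta$ and put $\iota_s(p)=((1-s)p+sp^*,s)$. By the claim and compactness, there is $s_0>0$ such that $\iota_s(\cN)\subset\Omega$ for $0<s\le s_0$. The homotopy consists of three stages.

First move $y\in U$ along a segment to $c(p(y),0)$. By \eqref{eq:cy} the segment lies in $B(x_j,2r_j)\subset O$, where $B_j$ is the largest ball with $p_j(y)>0$.

Next follow the path $c(\iota_s(p(y)))$, $0\le s\le s_0$. It lies in $O$ by Lemma \ref{barycentre}.

Finally, apply Lemma \ref{morse} to the compact set $\iota_{s_0}(\cN)$. The map obtained so far factors as $U\to T\xrightarrow{c}O$. So it is homotopic in $O$ to a composition $U\to K'\to O$, where $K'$ is a finite simplicial complex of dimension at most $n-1$. Since $O$ is open, the map $K'\to O$ is homotopic in $O$ to one that is affine on the simplices of a fine subdivision. Its image is the required polyhedron $K$. \qed

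\subsection{Proof of Theorem \ref{extension}.}
Apply Theorem \ref{boxing} to $f(Y)$. Extend the inclusion of $K$ to a piecewise affine map from the cone over $K$ to $B$, and let $P$ be the image. As $\dim K\le n-1$, this can be done inside any $(n-1)$-connected open set containing $K$. We obtain a homotopy $H:U\times[0,1]\to O\cup P$ from the inclusion to a constant map with some value $z_0$.

Choose a continuous $\chi:B\to[0,1]$ that vanishes on $f(Y)$ and equals $1$ on a neighbourhood of $B\setminus U$. Define $\Theta(z)=H(z,\chi(z))$ for $z\in U$, and $\Theta(z)=z_0$ otherwise. The map $\Theta:B\to O\cup P$ is continuous and fixes $f(Y)$ pointwise. By Dugundji's theorem \cite[Theorem 4.1]{D}, $f$ has a continuous extension $\bar f:X\to B$. Put $F=\Theta\circ\bar f$. Since $\dim P\le n<m+1$, we have $\HC_{m+1}(P)=0$. Hence
$$\HC_{m+1}(F(X))\le\HC_{m+1}(O)\le\HC_m(O)^{\frac{m+1}m}\le(2L)^{m+1}h^{\frac{m+1}m},$$
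as required. \qed

\section{The lower bound for the radius constant}

The next lemma is a form of Gromov's argument in \cite[Lemma 1.2.B]{G}. We will use it again in Section 5.

\begin{lemma}\label{covering}
Let a group $\pi$ act by isometries on a metric space $\tilde Z$, with $\dist(a,\gamma a)\ge6R>0$ for all $a\in\tilde Z$ and all $\gamma\ne1$. Suppose that $Z=\tilde Z/\pi$, with the quotient metric, is isometrically embedded in a Banach space, and write $\bar a$ for the image of $a$. Consider the pairs $(z,a)$ with $\|z-\bar a\|<R$, and identify $(z,a)$ with $(z,a')$ when $\dist(a,a')<2R$. The result is a principal $\pi$-bundle over $N_R(Z)$ whose restriction to $Z$ is $\tilde Z\to Z$.
\end{lemma}

\begin{proof}
If the balls $B(\bar a,R)$ and $B(\bar b,R)$ meet, there is exactly one $\gamma_{ab}\in\pi$ with $\dist(a,\gamma_{ab}b)<2R$. If the balls corresponding to $a,b,b'$ have a common point, then $\dist(\gamma_{ab}\gamma_{bb'}b',\gamma_{ab'}b')<6R$, and so $\gamma_{ab}\gamma_{bb'}=\gamma_{ab'}$. Thus the $\gamma_{ab}$ are the constant transition functions of a principal bundle, with local sections $z\mapsto(z,a)$. The map $a\mapsto(\bar a,a)$ identifies $\tilde Z$ with its restriction to $Z$.
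\end{proof}

We will cover a sphere by $e^{o(m)}$ open sets so that every chain of them joining antipodal points is long. The construction of \cite{AAK} divides the coordinates into groups, and uses one whole group together with one coordinate from each of the others. The trees below reproduce this pattern when their depth is two.

\begin{proof}[Proof of Theorem \ref{lower}]
Put
$$k=\Bigl\lfloor\frac{\log m}{2\log\log m}\Bigr\rfloor,\qquad b=k^2,\qquad\delta=\frac1{4k}.$$
Then $b^k\le m$, so there is a multiple $d=qb^k$ of $b^k$ with $n+1\le d\le2(n+1)$. Consider the rooted tree of depth $k$ in which the root has $qb$ children and every other internal vertex has $b$ children. It has $d$ leaves and at most $2d/b$ internal vertices.

Index the coordinates of $\R^d$ by the leaves. Let $S\cong S^n$ be the unit sphere of the maximum norm in a coordinate subspace $\R^{n+1}\subset\R^d$. For a vertex $v$, let $M_v(x)$ be the maximum of $|x_w|$ over the leaves $w$ of the subtree rooted at $v$.

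\smallskip
\emph{The covering.} A \emph{selection} $s$ assigns to each internal vertex $v$ one of its children $s(v)$. A leaf is \emph{watched} by $s$ if the path from the root to it contains at least one edge of the form $(v,s(v))$. The selected edges of any one level lead to at most $d/b$ leaves. So at most $kd/b=d/k$ leaves are watched.

A \emph{record} $a$ consists of a selection $s$ and of numbers $a_v\in\delta\Z\cap[-1,1]$, one for each internal vertex and one for each watched leaf. Let $U_a$ be the set of $x\in S$ such that
$$|M_v(x)-a_v|<\delta,\qquad M_{s(v)}(x)>M_v(x)-\delta,\qquad|x_w-a_w|<\delta$$
for all internal vertices $v$ and all watched leaves $w$. These open sets cover $S$. Let $\Gamma$ be the set of records with $U_a\ne\emptyset$. Counting the selections and the numbers gives
\begin{equation}\label{eq:count}
\log|\Gamma|\le\log d+\frac{2d}b\log b+\Bigl(\frac{2d}b+\frac dk\Bigr)\log(8k+1)=o(m).
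\end{equation}
Changing the signs of the numbers at the leaves defines an involution $a\mapsto-a$, with $U_{-a}=-U_a$. Join two records by an edge if their sets intersect. Since $S$ is connected, $\Gamma$ becomes a connected graph. We give its vertex set the graph metric.

\smallskip
\emph{Antipodal records are at distance greater than $k$.} Suppose not. Then there are records $a^0,\dots,a^k=-a^0$, possibly with repetitions, and points $x^j\in U_{a^j}\cap U_{a^{j+1}}$ for $0\le j<k$. Put $x^k=-x^0$, so that $x^{j-1},x^j\in U_{a^j}$ for $1\le j\le k$.

Let $s_j$ be the selection of $a^j$. Start at the root $v_0$ and put $v_j=s_j(v_{j-1})$. Then
$$M_{v_j}(x^j)>M_{v_{j-1}}(x^j)-\delta>M_{v_{j-1}}(x^{j-1})-3\delta .$$
Hence the leaf $w=v_k$ satisfies $|x^k_w|>1-3k\delta=1/4$. But $w$ is watched by each of $s_1,\dots,s_k$. Therefore $2|x^k_w|=|x^k_w-x^0_w|<2k\delta=1/2$, a contradiction.

\smallskip
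\emph{The map.} Embed the finite metric space $Z=\Gamma/\pm$ isometrically in $l_\infty^N$, where $N=|Z|$. Choose a partition of unity $\{\phi_a\}$ subordinate to $\{U_a\}$ with $\phi_{-a}(-x)=\phi_a(x)$. Define $f:\RP^n=S/\pm\to l_\infty^N$ by
$$f([x])=\sum_{a\in\Gamma}\phi_a(x)\,\bar a .$$
If $x\in U_a$, then $\|f([x])-\bar a\|\le1$. So the image $Y$ is covered by $N$ balls of radius $1$, and \eqref{eq:count} gives (1) for large $m$.

For large $m$ we also have $R+1<k/6$. Let $Q$ be the union of the closed balls of radius $R+1$ centred at the points of $Z$. It is a polyhedron, and $N_R(Y)\subset Q\subset N_{k/6}(Z)$. Lemma \ref{covering}, with radius $k/6$, provides a double covering of $Q$. Let $\zeta\in H^1(Q;\Z_2)$ be its class.

The rule $x\mapsto(f([x]),a)$ for $x\in U_a$ is a well-defined continuous equivariant map from $S$ to this covering. Hence $f^*\zeta$ is the generator of $H^1(\RP^n;\Z_2)$, and $\zeta^n$ evaluates to $1$ on $f_*[\RP^n]$. Finally, $Q\cup P$ is obtained from $Q$ by attaching cells of dimension at most $n$. So $H_n(Q;\Z_2)\to H_n(Q\cup P;\Z_2)$ is injective, and (2) follows.
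\end{proof}

\section{Proofs of the systolic inequalities}

On a Riemannian manifold we start from narrow Gaussians instead of the nerve of a covering. A Gaussian in $\R^n$ is spread over distances of order $\sqrt{n\tau}$, while $1$-Lipschitz functions fluctuate only by $\sqrt\tau$. This gains a factor of order $\sqrt n$ over a direct application of Theorem \ref{boxing}.

\begin{proposition}\label{riemannian}
Let a closed connected Riemannian manifold $M^n$ be embedded in a Banach space by a distance-preserving map, and let
$$R>R_0=\sqrt{\frac{2n}{\pi e}}\,\vol(M)^{1/n}.$$
Then the inclusion $M\to N_R(M)$ factors, up to homotopy, through a finite complex of dimension at most $n-1$.
\end{proposition}

\begin{proof}
Fix $\lambda>1$ with $\lambda^3R_0<R$. For $y\in M$, take the standard Gaussian measure on $T_yM$ conditioned on the ball of radius $a$ about the origin. Let $\nu_y$ be its image under $\xi\mapsto\exp_y(s\xi)$. If $a$ is large and then $s>0$ is small, the following hold for all $y$:
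\begin{itemize}
\item[(i)] $\int\log\frac{d\nu_y}{d\vol}\,d\nu_y<-\frac n2\log(2\pi es^2/\lambda^2)$;
\item[(ii)] every $1$-Lipschitz function on $M$ has variance at most $\lambda s^2$ with respect to $\nu_y$;
\item[(iii)] $\int\dist(x,y)\,d\nu_y(x)\le\sqrt n\,s$.
\end{itemize}
Indeed, the standard Gaussian on $\R^n$ has entropy $\frac n2\log(2\pi e)$ and mean distance at most $\sqrt n$ from the origin. By the Gaussian Poincar\'e inequality, $1$-Lipschitz functions have variance at most $1$. Conditioning decreases the mean distance, and changes the entropy by $o(1)$ as $a\to\infty$. Since Lipschitz functions on the ball extend to $\R^n$ with the same constant, conditioning multiplies the variance bound by at most the reciprocal of the measure of the ball. Finally, $\exp_y$ is $(1+o(1))$-bi-Lipschitz on the ball of radius $sa$ as $s\to0$, uniformly in $y$.

Partition $M$ into Borel sets $M_1,\dots,M_N$ of positive volume and diameter at most $\delta$, where $\sqrt\lambda\,s+\delta<\lambda s$. Use the notation of Section 2 with $x_i\in M_i$, $r_i=0$ and $\mu_i=\vol(M_i)$. Choose a finite set $\cG$ of functionals of norm at most $1$ such that $\max_{g\in\cG}g(x)\ge\|x\|/\lambda$ on the span of the $x_i$. Define $\Omega$ by
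\begin{equation}\label{eq:OmegaR}
E<\frac n2\log\frac{\lambda^4}{2\pi e},\qquad V_g<1\quad(g\in\cG),\qquad A_\bg<2\sqrt{n\tau}\quad(\bg\in\cG^N).
\end{equation}
By \eqref{eq:taubound}, $\tau<\lambda^4\vol(M)^{2/n}/(2\pi e)$ on $\Omega$. So Lemma \ref{morse} applies, by Lemmas \ref{variance} and \ref{distance}(b). Moreover, on $\Omega$ we have
\begin{equation}\label{eq:near}
\dist(c,M)\le\sum_ip_i\|x_i-c\|\le\lambda\max_\bg A_\bg<2\lambda\sqrt{n\tau}<\lambda^3R_0<R .
\end{equation}

Put $\tau_0=\lambda^2s^2$ and $p_i(y)=\nu_y(M_i)$. The map $p:M\to\overline\Delta$ is continuous, and the inequalities \eqref{eq:OmegaR} hold at $(p(y),\tau_0)$. The first follows from (i), since $\sum_ip_i\log(p_i/\mu_i)\le\int\log\frac{d\nu_y}{d\vol}\,d\nu_y$ by Jensen's inequality. By (ii), $V_g\le(\sqrt\lambda\,s+\delta)^2/\tau_0<1$. By (iii),
$$\|c-y\|\le\sum_ip_i\|x_i-y\|\le\sqrt n\,s+\delta<\sqrt{n\tau_0},$$
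and hence $A_\bg<2\sqrt{n\tau_0}$.

Mix $p(y)$ with a small multiple of a fixed point of $\Delta$. By compactness of $M$ these strict inequalities persist, and we obtain a continuous map $\iota:M\to\Omega$ with $\|c(\iota(y))-y\|<\sqrt{n\tau_0}<R$. So the inclusion of $M$ is homotopic in $N_R(M)$ to $c\circ\iota$. By \eqref{eq:near} this map factors as $M\to T\to N_R(M)$, where $T\supset\iota(M)$ is the set given by Lemma \ref{morse}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{systolic} and \ref{systolicHC}]
Apply Proposition \ref{riemannian} to the Kuratowski embedding. For $R>R_0$ the inclusion $M\to N_R(M)$ vanishes on $H_n$ with any coefficients. This proves the bound for the filling radius.

Now let $X$ be a finite complex with a length metric, embedded in $L^\infty(X)$, and suppose that $0<6R\le\sys_1(X)$. Every non-trivial deck transformation of the universal covering moves every point by at least $6R$. By Lemma \ref{covering}, the universal covering extends to a principal $\pi_1(X)$-bundle over $N_R(X)$. Hence the classifying map of $X$ factors, up to homotopy, through the inclusion $X\to N_R(X)$. If $X$ is $m$-essential, this inclusion therefore cannot factor through a complex of dimension $m-1$.

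For $X=M^n$ and $m=n$, Proposition \ref{riemannian} forces $R\le R_0$. In general, Theorem \ref{boxing} forces $R\le(5\sqrt m+27)\HC_m(X)^{1/m}$, since an isometric embedding does not increase the content. Taking $R=\sys_1(X)/6$ gives both systolic inequalities.
\end{proof}

\begin{thebibliography}{FHMNV}

\bibitem[AAK]{AAK} K. Adiprasito, S. Avvakumov, R. Karasev, \emph{A subexponential size triangulation of $\R P^n$}, arXiv:2009.02703.

\bibitem[AF]{AF} A. Andreotti, T. Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959), 713--717.

\bibitem[AN]{AN} S. Avvakumov, A. Nabutovsky, \emph{Boxing inequalities in Banach spaces and Riemannian manifolds}, arXiv:2304.02709.

\bibitem[B]{B} D. Braess, \emph{Morse-Theorie f\"ur berandete Mannigfaltigkeiten}, Math. Ann. 208 (1974), 133--148.

\bibitem[D]{D} J. Dugundji, \emph{An extension of Tietze's theorem}, Pacific J. Math. 1 (1951), 353--367.

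\bibitem[E]{E} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. 23 (2013), 532--569.

\bibitem[FHMNV]{FHMNV} F. Frick, K. Hosseini, E. Myzelev, A. Narnapatti, A. Vasileuski, \emph{Superpolynomial lower bounds for vertex numbers of real projective space triangulations via a topological Figiel--Lindenstrauss--Milman theorem}, arXiv:2609.10402.

\bibitem[G]{G} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.

\bibitem[H]{H} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem[La]{La} F. Laudenbach, \emph{A Morse complex on manifolds with boundary}, Geom. Dedicata 153 (2011), 47--57.

\bibitem[LLNR]{LLNR} Y. Liokumovich, B. Lishak, A. Nabutovsky, R. Rotman, \emph{Filling metric spaces}, Duke Math. J. 171 (2022), 595--632; arXiv:1905.06522.

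\bibitem[N]{N} A. Nabutovsky, \emph{Linear bounds for constants in Gromov's systolic inequality and related results}, Geom. Topol. 26 (2022), 3123--3142.

\bibitem[P]{P} P. Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. 30 (2020), 574--587.

\bibitem[S]{S} J.-P. Sha, \emph{$p$-convex Riemannian manifolds}, Invent. Math. 83 (1986), 437--447.

\bibitem[W]{W} S. Wenger, \emph{A short proof of Gromov's filling inequality}, Proc. Amer. Math. Soc. 136 (2008), 2937--2941.

\bibitem[Wu]{Wu} H. Wu, \emph{Manifolds of partially positive curvature}, Indiana Univ. Math. J. 36 (1987), 525--548.

\end{thebibliography}

\end{document}
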